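\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ab}[1]{\lvert#1\rvert}
\newcommand{\av}[1]{\langle#1\rangle}
\newcommand{\nq}[1]{\lVert#1\rVert_q}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\en}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\let\leq\leqslant
\let\geq\geqslant

\title{Finding optimal blowups one random vertex at a time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fox, Wigderson, and Zhou proved that a large $N$-vertex graph with at least $\gamma N^h$ copies of an $h$-vertex graph $H$ contains a blowup of $H$ with parts of size $\gamma^{1/2+o(1)}\log N$. We give a short, self-contained proof of their theorem. It uses no regularity lemma and treats all graphs $H$ at once. It also yields parts of size $\Omega_h(\log N/\log\frac1\gamma)$, which is the optimal dependence on $\gamma$ in Nikiforov's blowup theorem.
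\end{abstract}

\maketitle

\section{Introduction}

Let $H$ be a graph on the vertex set $[h]=\{1,\dots,h\}$. A graph $G$ contains the \emph{blowup} $H[t]$ if it has disjoint vertex sets $U_1,\dots,U_h$ of size $t$ such that $U_i$ is completely joined to $U_j$ whenever $ij\in E(H)$. By a \emph{copy} of $H$ we mean a labeled copy, that is, a tuple $(v_1,\dots,v_h)$ of distinct vertices with $v_iv_j\in E(G)$ for all $ij\in E(H)$. Counting copies in this way only weakens the hypotheses below. Logarithms are binary.

Generalizing the dense case of the K\H ov\'ari--S\'os--Tur\'an theorem \cite{KST}, Nikiforov \cite{Nik1,Nik2} showed that an $N$-vertex graph with at least $\gamma N^h$ copies of $H$ contains $H[t]$ with $t\geq(c-o(1))\log N$, for some $c>0$ depending only on $H$ and $\gamma$. Write $c_H(\gamma)$ for the best such $c$. If $H$ has an edge, then random graphs show that $c_H(\gamma)=O_H(1/\log\frac1\gamma)$.

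Nikiforov's lower bound on $c_H(\gamma)$ is a power of $\gamma$ whose exponent grows with $h$. R\"odl and Schacht \cite{RS} reduced the exponent to $1+o(1)$, and Fox, Luo, and Wigderson \cite{FLW} reduced it to $1-1/e(H)+o(1)$. Mubayi \cite{Mub} recently found a short argument which extends Nikiforov's theorem to hypergraphs; for graphs it gives $c_H(\gamma)=\Omega_H(\gamma)$. For triangle-free $H$, Gir\~ao, Hunter, and Wigderson \cite{GHW} matched the random construction up to a constant factor. The strongest bound we know of for general $H$ is the following.

\begin{theorem}[Fox--Wigderson--Zhou {\cite[Theorem 1.2]{FWZ}}]\label{thm:fwz}
For each $h$-vertex graph $H$ there is $\delta_H>0$ with the following property. If\footnote{The restriction $\gamma\leq\frac12$ is also made in the proof in \cite{FWZ}.} $0<\gamma\leq\frac12$ and $N$ is large enough, then any $N$-vertex graph with at least $\gamma N^h$ copies of $H$ contains $H[t]$ for some $t\geq\delta_H\sqrt\gamma\,(\log\frac1\gamma)^{-2}\log N$.
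\end{theorem}

Our aim is to give a simpler proof of Theorem \ref{thm:fwz}. The argument proves a stronger statement.

\begin{theorem}\label{thm:main}
For each $h$ there is $\delta>0$ with the following property. Let $H$ be an $h$-vertex graph, let $0<\gamma\leq\frac12$, and suppose that $\log N\geq\delta^{-1}(\log\frac1\gamma)^2$. Then any $N$-vertex graph with at least $\gamma N^h$ copies of $H$ contains $H[t]$ for some
\[
t\geq\frac{\delta\log N}{\log\frac1\gamma}.
\]
\end{theorem}

Theorem \ref{thm:fwz} follows because $\sqrt\gamma\leq1\leq\log\frac1\gamma$. Moreover, $c_H(\gamma)=\Theta_H(1/\log\frac1\gamma)$ for every $H$ with an edge, which settles the main question left open in \cite[Section 7]{FWZ}.

The proof in \cite{FWZ} reduces to cliques, prepares the graph with a regularity lemma and a counting lemma, and inducts on the size of the clique. It runs two different iterations, combines them for triangles through a switching argument, and ends with the K\H ov\'ari--S\'os--Tur\'an theorem. We replace all of this by a single random step, repeated $ht$ times. The complete proof is in Sections \ref{sec:prelim}--\ref{sec:main}, and it relies only on the inequalities of Jensen and Minkowski.

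Two of our ingredients come from earlier work. The first is the framework of \cite{FWZ}: the energy function, the passage to subsets of maximum energy, and the selection of one vertex at a time. The second is the method of Kelley and Meka \cite{KM}, who work with moments of logarithmic order and use the nonnegativity of odd moments to turn one-sided estimates into two-sided ones. It was adapted to matrices by Kelley, Lovett, and Meka \cite{KLM}, and to general subgraph counts by Filmus, Hatami, Hosseini, and Kelman \cite{FHHK}. Kelley and Lyu \cite{KL} sharpened the matrix version by trading the size of a submatrix against its density. Our Lemma \ref{lem:conc} is a variant of these results, and we prove it from scratch. Nonnegativity of moments also underlies the geometric lemma of Balister et al.\ \cite{Bal}, which was suggested in \cite{FWZ} as a possible route to better bounds. Our contribution is to maximize the energy of the copies of $H$ themselves, and to choose the next vertex and the next sets using the pair marginals of a random copy. One maximization then makes the Kelley--Meka method apply to all of these marginals together.

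Section \ref{sec:overview} describes the idea informally. Section \ref{sec:prelim} proves the moment inequality and introduces the energy. Section \ref{sec:step} shows how to select one vertex, and Section \ref{sec:main} deduces Theorem \ref{thm:main}. Section \ref{sec:remarks} mentions two remaining questions.

\section{Proof overview}\label{sec:overview}

We maintain sets $A_1,\dots,A_h$, where $A_i$ holds the candidates for the $i$th part of the blowup. When a vertex $c\in A_i$ is added to that part, the sets $A_j$ with $ij\in E(H)$ must shrink into the neighborhood of $c$. We want to do this about $R\approx\log N/q$ times, where $q\approx\log\frac1\gamma$. We can afford to lose a factor $1-O(q/R)$ in the density of copies of $H$ at each step, since the total loss is then a fixed power of $\gamma$.

We choose $c\in A_i$ uniformly at random. For $j\neq i$, we keep each $a\in A_j$ with probability proportional to the number of copies having $a$ in position $j$ and $c$ in position $i$. Call this number, suitably normalized, $f_{j,a}(c)$. A tuple $(a_1,\dots,a_h)$ then survives with probability proportional to the weighted codegree
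\[
Q(a_1,\dots,a_h)=\E_c\prod_j f_{j,a_j}(c).
\]
If $Q$ were constant, then copies of $H$ would survive at the same rate as all other tuples, and no density would be lost. Copies form a $2^{-O(q)}$ fraction of all tuples, so it is enough to show that $Q$ is within $O(q/R)$ of $1$ in the $L^q$ norm.

Before each step we pass to subsets of maximum energy. After this, no choice of large subsets is noticeably denser than the whole, and this bounds the upper tail of $Q$. The lower tail comes from positivity. Up to terms with fewer factors, which are handled by induction, $Q-1$ has nonnegative odd moments once the factors are made identically distributed. Hence it cannot deviate downwards much more than it deviates upwards.

\section{Preliminaries}\label{sec:prelim}

In this section and the next we fix an odd positive integer $q$ and an integer $R\geq q$, and we put
\[
M=2^q\qquad\text{and}\qquad\eps=\frac1{2R}.
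\]
Implied constants never depend on $q$ or $R$. All probability spaces are finite. For a real random variable $Z$, let $Z_+=\max\{Z,0\}$ and $\nq Z=(\E\ab Z^q)^{1/q}$. For a function $f$ on a nonempty finite set $C$, let $\av f=\frac1{\ab C}\sum_{c\in C}f(c)$.

\subsection{A moment inequality}

\begin{definition}
A random function $f\colon C\to[0,M]$ is \emph{spread} if
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} $\av f\geq1-1/R$ for every outcome of $f$, and
\item\label{S2} $\E[\av{fw}^R]\leq2\av w^{R-1/2}$ for every fixed function $w\colon C\to[0,1]$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:conc}
If $f_1,\dots,f_k$ are independent samples of a spread random function $f$, then
\[
\nq{\av{f_1\dotsm f_k}-1}=O_k(q/R).
\]
\end{lemma}

\begin{proof}
Write $P_k=\av{f_1\dotsm f_k}$, with $P_0=1$. We first bound the upper tail. Condition on $f_1,\dots,f_{k-1}$ and apply \ref{S2} to $f_k$ with $w=f_1\dotsm f_{k-1}/M^{k-1}$. Together with Jensen's inequality, this gives
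\[
\E[P_k^R]\leq2M^{(k-1)/2}\,\E[P_{k-1}^{R-1/2}]\leq M^k\,\E[P_{k-1}^R]^{1-\eps},
\]
so $\E[P_k^R]\leq M^{k^2}$ by induction. For $x\geq0$ we have $(1+x)^R\geq\binom Rqx^q\geq(Rx/q)^q$. Thus $(P_k-1)_+^q\leq(q/R)^qP_k^R$, and since $M^{1/q}=2$,
\begin{equation}\label{eq:upper}
\nq{(P_k-1)_+}\leq2^{k^2}q/R.
\end{equation}

We now prove the lemma by induction on $k$. The case $k=0$ is trivial, and the case $k=1$ follows from \eqref{eq:upper} and \ref{S1}. For $k\geq2$, write $P_k-1=Z+Y$, where
\begin{align*}
Z&=\av{f_1\dotsm f_{k-2}(f_{k-1}-1)(f_k-1)},\\
Y&=(P_{k-1}-1)+(\av{f_1\dotsm f_{k-2}f_k}-1)-(P_{k-2}-1).
\end{align*}
The induction hypothesis applies to each of the three terms of $Y$, so $\nq Y=O_k(q/R)$. Expanding $Z^q$ and using independence, we get
\[
\E[Z^q]=\frac1{\ab C^q}\sum_{c_1,\dots,c_q\in C}\Bigl(\E\prod_{\ell=1}^qf(c_\ell)\Bigr)^{k-2}\Bigl(\E\prod_{\ell=1}^q(f(c_\ell)-1)\Bigr)^2\geq0.
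\]
As $q$ is odd, $\ab Z^q=2Z_+^q-Z^q$, and therefore $\nq Z\leq2\nq{Z_+}$. Also $Z_+\leq(P_k-1)_++\ab Y$. By \eqref{eq:upper},
\[
\nq{P_k-1}\leq2\nq{Z_+}+\nq Y\leq2\nq{(P_k-1)_+}+3\nq Y=O_k(q/R).\qedhere
\]
\end{proof}

\subsection{Energy and balanced boxes}

Fix a graph $G$ and a graph $H$ on $[h]$. A \emph{box} is a product $\A=A_1\times\dots\times A_h$ of subsets of $V(G)$, which need not be disjoint. Let $e(\A)$ be the number of tuples in $\A$ that are copies of $H$. The \emph{density} and the \emph{energy} of $\A$ are
\[
d(\A)=\frac{e(\A)}{\ab\A}\qquad\text{and}\qquad\en(\A)=\frac{e(\A)}{\ab\A^{1-\eps}}=d(\A)\ab\A^\eps,
\]
both taken to be $0$ if $\A$ is empty. This energy is a power of the one in \cite{FWZ}. We call $\A$ \emph{balanced} if no box inside it has larger energy. Every box contains a balanced box of at least the same energy, namely a sub-box of maximum energy.

\begin{lemma}\label{lem:jensen}
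Let $\A$ be a box with $e(\A)>0$, and let $\X$ be a random sub-box of $\A$. If $\en(\X)\leq\theta\,\en(\A)$ for every outcome of $\X$, then
\[
\frac{\E\,e(\X)}{e(\A)}\leq\theta\left(\frac{\E\ab\X}{\ab\A}\right)^{1-\eps}.
\]
In particular, this holds with $\theta=1$ if $\A$ is balanced.
\end{lemma}

\begin{proof}
The hypothesis says that $e(\X)/e(\A)\leq\theta(\ab\X/\ab\A)^{1-\eps}$. Take expectations and use the concavity of $x^{1-\eps}$.
\end{proof}

\section{The iterative step}\label{sec:step}

Throughout this section, $\A$ is a balanced box with $d(\A)\geq1/M$, and $i\in[h]$ is an index such that the set $C=A_i$ has at least $R$ elements. Let $(v_1,\dots,v_h)$ be a uniformly random copy of $H$ in $\A$. For $j\in[h]$ and $a\in A_j$, define a function on $C$ by
\[
f_{j,a}(c)=\begin{cases}
\ab{A_j}\ab C\Pr(v_j=a,\ v_i=c)&\text{if }j\neq i,\\
\mathbf 1_{a\neq c}&\text{if }j=i.
\end{cases}
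\]
The second case serves only to stop us from selecting a vertex twice.

\begin{lemma}\label{lem:spread}
Fix $j\in[h]$. If $a\in A_j$ is uniformly random, then $f_{j,a}$ is spread.
\end{lemma}

\begin{proof}
If $j=i$, this holds because $\av{f_{i,a}}=1-1/\ab C$ and $\av{f_{i,a}w}\leq\av w\leq1$. So let $j\neq i$. At most $\ab\A/(\ab{A_j}\ab C)$ tuples of $\A$ have prescribed entries in positions $i$ and $j$, so $f_{j,a}\leq1/d(\A)\leq M$.

Deleting a vertex $a$ from $A_j$ does not increase the energy, so
\[
1-\Pr(v_j=a)\leq\Bigl(1-\frac1{\ab{A_j}}\Bigr)^{1-\eps}\leq1-\frac{1-\eps}{\ab{A_j}}.
\]
Hence $\av{f_{j,a}}=\ab{A_j}\Pr(v_j=a)\geq1-\eps$ for every $a\in A_j$, which gives \ref{S1}.

For \ref{S2}, fix $w\colon C\to[0,1]$ and $x>0$. Let $S=\{a\in A_j:\av{f_{j,a}w}^R\geq x\}$ and $\sigma=\ab S/\ab{A_j}$. Form a random sub-box $\X$ of $\A$ by replacing $A_j$ with $S$ and keeping each $c\in A_i$ with probability $w(c)$. Then
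\[
\frac{\E\ab\X}{\ab\A}=\sigma\av w\qquad\text{and}\qquad\frac{\E\,e(\X)}{e(\A)}=\frac1{\ab{A_j}}\sum_{a\in S}\av{f_{j,a}w}\geq\sigma x^{1/R}.
\]
By Lemma \ref{lem:jensen}, $\sigma x^{1/R}\leq(\sigma\av w)^{1-\eps}$. Raising this to the power $2R$ gives $\sigma\leq(b/x)^2$, where $b=\av w^{R-1/2}$. Therefore
\[
\E[\av{f_{j,a}w}^R]\leq\int_0^\infty\min\{1,(b/x)^2\}\,dx=2b.\qedhere
\]
\end{proof}

We can now select a vertex of $A_i$ at a small cost in energy.

\begin{proposition}\label{prop:step}
There is a positive integer $\kappa$, depending only on $h$, for which the following holds. With $\A$ and $i$ as above, there are a vertex $c\in A_i$ and a box $\X=X_1\times\dots\times X_h\subseteq\A$ such that
\begin{enumerate}[label=(\roman*)]
\item\label{it:adj} $c$ lies in none of $X_1,\dots,X_h$, and $c$ is adjacent to all of $X_j$ whenever $ij\in E(H)$;
\item\label{it:energy} $\en(\X)\geq(1-\kappa q/R)\,\en(\A)$.
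\end{enumerate}
\end{proposition}

\begin{proof}
Choose $c\in C$ uniformly at random. Then, independently for each $j\in[h]$ and $a\in A_j$, put $a$ into $X_j$ with probability $f_{j,a}(c)/M$. Every outcome satisfies \ref{it:adj}. Indeed, $f_{i,c}(c)=0$, and if $f_{j,a}(c)>0$ with $j\neq i$, then some copy of $H$ has $a$ in position $j$ and $c$ in position $i$.

A tuple $\mathbf a=(a_1,\dots,a_h)\in\A$ belongs to $\X$ with probability $Q(\mathbf a)/M^h$, where
\[
Q(\mathbf a)=\av{f_{1,a_1}\dotsm f_{h,a_h}}.
\]
To estimate $Q$, let $f=f_{j,a}$, where first $j\in[h]$ and then $a\in A_j$ are chosen uniformly at random. Averaging Lemma \ref{lem:spread} over $j$ shows that $f$ is spread. Take independent samples $f_1,\dots,f_h$ of $f$, and let $D=\nq{\av{f_1\dotsm f_h}-1}$. Then $D=O_h(q/R)$ by Lemma \ref{lem:conc}. With probability $h^{-h}$ the sampled indices $j$ are $1,\dots,h$ in this order, and conditioned on this event the sampled vertices form a uniformly random element of $\A$. Hence
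\[
\frac1{\ab\A}\sum_{\mathbf a\in\A}\ab{Q(\mathbf a)-1}^q\leq h^hD^q.
\]
Put $\eta=2h^hD$. For any $T\subseteq\A$ with $\ab T\geq\ab\A/M$, Jensen's inequality now gives
\[
\biggl|\frac1{\ab T}\sum_{\mathbf a\in T}Q(\mathbf a)-1\biggr|\leq\biggl(\frac1{\ab T}\sum_{\mathbf a\in T}\ab{Q(\mathbf a)-1}^q\biggr)^{1/q}\leq(Mh^h)^{1/q}D\leq\eta.
\]
Taking $T$ to be first the set of copies of $H$ in $\A$, and then all of $\A$, we obtain
\[
\frac{\E\,e(\X)}{e(\A)}\geq\frac{1-\eta}{M^h}\qquad\text{and}\qquad\frac{\E\ab\X}{\ab\A}\leq\frac{1+\eta}{M^h}.
\]
Let $\theta$ be the largest value of $\en(\X)/\en(\A)$ over all outcomes. By Lemma \ref{lem:jensen}, $1-\eta\leq\theta(1+\eta)M^{h\eps}$, and so
\[
\theta\geq\frac{1-\eta}{1+\eta}\,2^{-hq/(2R)}\geq1-2\eta-\frac{hq}R.
\]
Since $\eta=O_h(q/R)$, an outcome attaining $\theta$ satisfies \ref{it:energy}.
\end{proof}

\section{The optimal bound in Nikiforov's theorem}\label{sec:main}

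\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\kappa$ be as in Proposition \ref{prop:step}, and put $\delta=1/(96\kappa h)$ and $L=\log\frac1\gamma\geq1$. Choose an odd integer $q$ with $2L\leq q\leq4L$, and set
\[
R=\left\lfloor\frac{\log N}{3q}\right\rfloor,\qquad t=\left\lfloor\frac R{4\kappa h}\right\rfloor,\qquad M=2^q,\qquad\eps=\frac1{2R}.
\]
Thus $\gamma\geq M^{-1/2}$ and $N\geq M^{3R}$. The hypothesis $\log N\geq96\kappa hL^2$ gives $R\geq2\kappa q$, and also
\[
t\geq\left\lfloor\frac{\log N}{48\kappa hL}\right\rfloor\geq\frac{\delta\log N}L.
\]

Let $G$ be the given graph. Start from the box $V(G)^h$, whose energy is at least $\gamma N^{h\eps}$, and from empty sets $U_1,\dots,U_h$. For each $i\in[h]$ in turn, perform the following step $t$ times. Pass to a sub-box $\A$ of maximum energy in the current box, apply Proposition \ref{prop:step} to $\A$ and $i$, add the vertex $c$ to $U_i$, and make $\X$ the current box.

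We check that the proposition applies at every step. The box $\A$ is balanced by its choice. Since $\kappa q/R\leq\frac12$, each earlier step multiplied the energy by at least $1-\kappa q/R\geq2^{-2\kappa q/R}=M^{-2\kappa/R}$. There were at most $ht\leq R/(4\kappa)$ such steps, so
\[
d(\A)\left(\frac{\ab\A}{N^h}\right)^{\eps}=\frac{\en(\A)}{N^{h\eps}}\geq\gamma M^{-1/2}\geq\frac1M.
\]
Both factors on the left are at most $1$, so each is at least $1/M$. Hence $d(\A)\geq1/M$ and $\ab{A_i}\geq\ab\A/N^{h-1}\geq M^{-2R}N\geq M^R\geq R$, as required.

The boxes are nested. By Proposition \ref{prop:step}\ref{it:adj}, a vertex placed in $U_i$ is therefore distinct from all vertices selected later, and it is adjacent to all vertices later placed in a set $U_j$ with $ij\in E(H)$. So $U_1,\dots,U_h$ are the parts of a blowup $H[t]$ in $G$.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

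Theorem \ref{thm:main} allows $\gamma$ to be as small as $2^{-\sqrt{\delta\log N}}$, whereas the argument of \cite{FWZ} needs $\gamma$ to be at least a negative power of $\log N$. Our restriction arises because Proposition \ref{prop:step} says nothing unless $R>\kappa q$. No such restriction is needed for triangle-free $H$ \cite{GHW}, and we do not know whether it can be removed in general.

One may also ask for the optimal dependence on $\gamma$ in Mubayi's hypergraph theorem \cite{Mub}. Our proof uses the fact that selecting a vertex of a graph imposes conditions only on single vertices, so that the remaining candidates still form a box. This fails in higher uniformity.

\end{document}
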